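\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\hh}{{\mathbb H}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\mbar}{\overline{\mathcal{M}}}
\newcommand{\End}{\mathcal{E}nd\,}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dirr}{\delta_{\rm irr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Instanton bundles and the Kodaira dimension of $\overline{\mathcal{M}}_{14,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\overline{\mathcal{M}}_{14,n}$ is of general type for $n\geq 7$, which settles the cases $n=7,8,9$. The universal seventh symmetric product in genus $14$ is also of general type. The proof uses a Koszul-type divisor attached to rank two bundles with canonical determinant and eight sections. We show that it is a proper divisor by specializing to half-canonical space curves, where the question reduces to a $4\times 4$ quaternionic matrix built from an instanton.
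\end{abstract}

\maketitle

\section{Introduction}

For fixed $g\le 16$, the moduli space $\mbar_{g,n}$ is uniruled when $n$ is small and of general type when $n$ is large. Locating the transition is a basic problem in the birational geometry of these spaces. Agostini and Barros \cite{AB} studied it from the uniruled side in the range $12\le g\le 16$. The results on the other side go back to Logan \cite{Lo} and Farkas \cite{F1}; see also \cite{Ka}. In genus $14$ these works give the following picture.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
\rule{0pt}{2.5ex} & $n\le 3$ & $4\le n\le 9$ & $n\ge 10$\\ \hline
\rule{0pt}{2.7ex} $\mbar_{14,n}$ & uniruled & not decided & general type\\ \hline
\end{tabular}
\end{center}
Our main result closes the upper half of this gap. We work over $\cc$.

\begin{theorem}\label{thm1}
The moduli space $\mbar_{14,n}$ is of general type for every $n\geq 7$.
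\end{theorem}

For seven points the conclusion survives when the ordering is forgotten.

\begin{theorem}\label{thm2}
The universal symmetric product $\mbar_{14,7}/\mathfrak{S}_7$ is of general type.
\end{theorem}

The main ingredient is a divisor on $\mbar_{14}$ whose slope is below the Brill--Noether slope $34/5$.

\begin{proposition}\label{prop:slope}
The class $20\lambda-3\delta_0-16(\delta_1+\dots+\delta_7)$ on $\mbar_{14}$ is $\qq$-effective.
\end{proposition}

The ratio $20/3$ cannot be lowered, because the pencils of \cite[\S 4.2]{AB} pass through the general curve and have $\lambda=21$ and $\delta_0=140$.

Rank two bundles with canonical determinant, in the sense of Mukai \cite{Mu}, have produced divisors of small slope in genus $10$ \cite{FP} and in genus $13$ \cite{FJP}. They underlie the recent proofs that $\mbar_{16}$ is uniruled \cite{FV2} and that $\mbar_{19}$ and $\mbar_{20}$ are of general type \cite{F2}. We combine this idea with the Koszul divisors of \cite{F1}. If $E$ has canonical determinant and is generated by eight sections, with kernel bundle $M_E$, then $\bigwedge^3M_E\otimes\omega_C$ has $56$ obvious sections. The existence of a further one is a divisorial condition, of class proportional to
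\[
20\lambda-3\delta_0+(g-14)\,h,
\]
where $h$ is a tautological class depending on $E$. In genus $14$ the last term vanishes, so no intersection theory on the moduli of bundles is needed.

It remains to show that this condition fails on a general curve. We specialize to $E=\theta\oplus\theta$, where $\theta$ is a theta characteristic embedding $C$ in $\pp^3$ as the zero locus of a section of a twisted instanton bundle. The condition can then be read off from the ADHM data \cite{ADHM}. Finally, we combine Proposition \ref{prop:slope} with a divisor of Logan and with a divisor defined by quadrics, in the spirit of \cite{Ka}.

The method does not reach the Kodaira dimension of $\mbar_{17}$ or $\mbar_{18}$, since for $g>14$ we do not control the class $h$. We also prove nothing about $\mbar_{14,n}$ for $4\le n\le 6$.

In Section \ref{sec:ineq} we compute the divisor class, assuming that a suitable bundle exists on the general curve. In Section \ref{sec:inst} we construct such a bundle on a half-canonical curve. In Section \ref{sec:def} we deform it to the general curve and prove Proposition \ref{prop:slope}. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec:pointed}.

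\section{A general inequality}\label{sec:ineq}

Let $C$ be a smooth curve and let $E$ be a rank two bundle with $\det E\cong\omega_C$. When $E$ is globally generated, we write $M_E$ for the kernel of $H^0(E)\otimes\oo_C\to E$. We consider the following condition.
\begin{itemize}
\item[$(\star)$] The bundle $E$ is globally generated and $h^0(E)=8$. There are four distinct points $x_i$ with $H^0(E(-x_1-\dots-x_4))=0$. Moreover, $h^0(\bigwedge^3M_E\otimes\omega_C)\le 56$.
\end{itemize}
Let $\mbar_g^{\,\rm irr}\subset\mbar_g$ be the open set of irreducible curves.

\begin{proposition}\label{prop:ineq}
If the general curve of genus $14$ carries a bundle satisfying $(\star)$, then $20\lambda-3\delta_0$ is $\qq$-effective on $\mbar_{14}^{\,\rm irr}$.
\end{proposition}

We must allow the bundle to degenerate along arbitrary divisors of the moduli space. We control the degeneration through the determinant map
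\[
\Phi\in\textstyle\bigwedge^2V^\vee\otimes H^0(\omega_C),\qquad V=H^0(E).
\]
Its value $\Phi(x)$ at a point of $C$ is a decomposable $2$-form, defined up to scale. Under $(\star)$ the evaluation $V\to\bigoplus E_{x_i}$ is bijective, so the Pfaffian of $\sum\Phi(x_i)$ is nonzero. Hence $\Phi$ is semistable for the action of $SL(V)$.

\begin{lemma}\label{lem:git}
Let $C$ be an irreducible stable curve and let $\dim V=8$. Let $\Phi\in\bigwedge^2V^\vee\otimes H^0(\omega_C)$ be $SL(V)$-semistable, with all values $\Phi(x)$ decomposable. Then the contractions
\[
V\longrightarrow V^\vee\otimes H^0(\omega_C),\qquad
\textstyle\bigwedge^5V\longrightarrow\bigwedge^3V\otimes H^0(\omega_C)
\]
are injective.
\end{lemma}

\begin{proof}
If $v\ne0$ lies in the first kernel, then $\Phi\in\bigwedge^2v^\perp\otimes H^0(\omega_C)$, and $\Phi$ is unstable.

A nonzero element of the second kernel corresponds to a form $0\ne\alpha\in\bigwedge^3V^\vee$ with $\alpha\wedge\Phi(x)=0$ for all $x$. If $\Phi(x)\neq0$ and $P_x\subset V^\vee$ is the corresponding plane, this means that $\alpha\in P_x\wedge\bigwedge^2V^\vee$. The weights $(3,3,-1,\dots,-1)$ show that $\alpha$ is unstable. By Kempf's theorem \cite{Ke}, the optimal destabilizing one-parameter subgroups of $\alpha$ are the splittings of a single weighted flag on $V^\vee$.

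Fix $x$ with $\Phi(x)\ne0$. Choose a basis $e_1,\dots,e_8$ which splits this flag and has $P_x=\langle e_1,e_2\rangle$, and let $w=(w_1,\dots,w_8)$ be the weights of the basis vectors. By optimality, $w$ is a positive multiple of the point nearest the origin in the convex hull of the torus weights of $\alpha$. Every monomial of $\alpha$ involves $e_1$ or $e_2$. So its weight $\chi$, normalized by $\sum\chi_i=0$, satisfies $\chi_1+\chi_2\ge 1-\frac34>0$. Therefore $w_1+w_2>0$.

Thus every $\Phi(x)$ lies in the positive part of the filtration of $\bigwedge^2V^\vee$ induced by the flag. The flag does not depend on $x$, so $\Phi$ is unstable.
\end{proof}

The next lemma will account for sheaves that are not locally free at a node. Put $f(y)=\{y\}(1-\{y\})$, where $\{y\}$ is the fractional part of $y$.

\begin{lemma}\label{lem:convex}
If $y_1,\dots,y_6$ are real numbers with integral sum, then
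\[
\sum_{i<j<k}f(y_i+y_j+y_k)\le 6\sum_if(y_i).
\]
\end{lemma}

\begin{proof}
We may assume that $y$ lies in the polytope $\{y\in[0,1]^6:\sum y_i=m\}$ for an integer $m$. There $\sum_{i<j<k}(y_i+y_j+y_k)^2=6\sum y_i^2+4m^2$. Hence the left side minus the right side equals
\[
\sum_{i<j<k}\tilde f(y_i+y_j+y_k)-4m^2-6m,\qquad\text{where }\tilde f(s)=f(s)+s^2 .
\]
The function $\tilde f$ is the piecewise linear interpolation of $s^2$ at the integers, so this expression is convex in $y$. The vertices of the polytope are integral, and the expression vanishes at them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ineq}]
We keep the genus $g$ in the notation until the end.

\emph{Step 1: extending $\Phi$.} There is a normal variety $Y$, finite and surjective over $\mbar_g^{\,\rm irr}$, which carries a family of stable curves $X\to Y$ inducing this map \cite[Ch.~XII, \S9]{ACG}. Let $\mathbb{E}$ be its Hodge bundle. After normalizing $Y$ in a finite extension of its function field, we may assume that the generic fibre carries a bundle $E$ satisfying $(\star)$. The tensor $\Phi$ is then defined and semistable over a dense open subset of $Y$.

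At each of the finitely many prime divisors in the complement, apply semistable reduction for the quotient of $\pp(\bigwedge^2V^\vee\otimes\cc^g)$ by $SL(V)$ (see \cite[Theorem A.8]{AHH}). It says that, after a finite extension of the valued field, a change of basis of $V$ and a rescaling make $\Phi$ integral with semistable reduction. Pass to a Galois extension containing all these extensions, so that the same holds at every divisor above the given ones.

From now on we freely remove closed subsets of codimension at least two from $Y$. We may assume that $Y$ is smooth, that the singular fibres lie over a smooth divisor, and that each has one node. The chosen bases and scalings define a rank $8$ bundle $\mathcal{V}$, a line bundle $\mathcal{L}$ and a map
\[
\Phi\colon\textstyle\bigwedge^2\mathcal{V}\longrightarrow\mathbb{E}\otimes\mathcal{L}
\]
which is semistable at every point of $Y$. Set
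\[
v=c_1(\mathcal{V}),\qquad l=c_1(\mathcal{L}),\qquad h=4l-v .
\]

\emph{Step 2: extending the bundles.} Along the nodes, $X$ has local equation $xy=t^n$. Let $\pi\colon\mathcal{X}\to Y$ be the associated twisted curve. It is a smooth Deligne--Mumford stack with coarse space $X$ and stabilizer $\mu_n$ at such a node. Its relative dualizing sheaf $\omega$ is pulled back from $X$.

Let $\mathcal{M}\subset\pi^*\mathcal{V}$ be the saturated subsheaf extending $M_E$, and let $\mathcal{E}=(\pi^*\mathcal{V}/\mathcal{M})^{\vee\vee}$. Both are reflexive, hence locally free outside codimension three in $\mathcal{X}$. So we may assume that they are vector bundles. We have an exact sequence
\begin{equation}\label{eq:four}
0\longrightarrow\mathcal{M}\longrightarrow\pi^*\mathcal{V}\longrightarrow\mathcal{E}\longrightarrow\mathcal{Q}\longrightarrow0,
\end{equation}
where the support of $\mathcal{Q}$ has codimension at least two and may be assumed finite over $Y$.

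The fibres are integral and $\Phi$ is nonzero on each of them. Hence $\bigwedge^2\pi^*\mathcal{V}\to\omega\otimes\pi^*\mathcal{L}$ is surjective outside codimension two, and $\det\mathcal{E}=\omega\otimes\pi^*\mathcal{L}$. Put $\mathcal{W}=\bigwedge^3\mathcal{M}\otimes\omega$.

\emph{Step 3: two upper bounds.} Write $d(\mathcal{G})=c_1(R\pi_*\mathcal{G})$, and write $A\le B$ if $B-A$ is $\qq$-effective on $Y$. Suppose that a bundle $\mathcal{G}$ satisfies $\mathcal{G}\cong\mathcal{G}^\vee\otimes\omega\otimes\pi^*\mathcal{N}$ for a line bundle $\mathcal{N}$. Suppose also that $\mathcal{A}\to\pi_*\mathcal{G}$ is a map from a bundle of rank $r$, such that $\mathcal{A}_y\to H^0(\mathcal{G}_y)$ is always injective and generically bijective. Then $\mathcal{A}=\pi_*\mathcal{G}$ in codimension one, and duality gives $(R^1\pi_*\mathcal{G})^\vee=\mathcal{A}\otimes\mathcal{N}^{-1}$. The torsion of $R^1\pi_*\mathcal{G}$ has effective first Chern class, so
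\[
d(\mathcal{G})\le 2c_1(\mathcal{A})-r\,c_1(\mathcal{N}).
\]

By Lemma \ref{lem:git} and $(\star)$, this applies to $\mathcal{G}=\mathcal{E}$, with $\mathcal{A}=\mathcal{V}$ and $\mathcal{N}=\mathcal{L}$. It also applies to $\mathcal{G}=\mathcal{W}$, with $\mathcal{A}=\bigwedge^5\mathcal{V}\otimes\mathcal{L}^{-1}$ and $\mathcal{N}=\det\mathcal{V}\otimes\mathcal{L}^{-1}$. Indeed, the contraction $\pi^*\mathcal{A}\to\bigwedge^3\pi^*\mathcal{V}\otimes\omega$ factors through $\mathcal{W}$ away from the support of $\mathcal{Q}$, and therefore everywhere. We obtain
\begin{equation}\label{eq:upper}
d(\mathcal{E})\le 2v-8l=-2h,\qquad d(\mathcal{W})\le 2(35v-56l)-56(v-l)=-14h .
\end{equation}
Since $d(\mathcal{Q})\ge0$, the sequence \eqref{eq:four} now gives
\begin{equation}\label{eq:M}
d(\mathcal{M})\ge d(\pi^*\mathcal{V})-d(\mathcal{E})\ge 8\lambda-(g-1)v+2h .
\end{equation}

\emph{Step 4: Riemann--Roch.} Put $K=c_1(\omega)$ and $\kappa=\pi_*K^2=12\lambda-\delta_0$. Grothendieck--Riemann--Roch for Deligne--Mumford stacks \cite{To} gives, for a bundle $\mathcal{G}$,
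\begin{equation}\label{eq:grr}
d(\mathcal{G})=\operatorname{rk}(\mathcal{G})\,\lambda+\pi_*\Big(\ch_2(\mathcal{G})-\tfrac12c_1(\mathcal{G})K\Big)-\sum_{\Delta}\frac{n}{2}\sum_if\Big(\frac{a_i}{n}\Big)\,[\Delta].
\end{equation}
Here $\Delta$ runs over the prime divisors of $Y$ with singular fibres, $\mu_n$ is the stabilizer at the node, and the $a_i$ are its weights on $\mathcal{G}$. The last term is the contribution of the twisted sectors to $\mathcal{G}-\operatorname{rk}(\mathcal{G})\oo$, evaluated by the identity
\[
\frac1n\sum_{\zeta\in\mu_n\setminus\{1\}}\frac{\zeta^a-1}{(1-\zeta)(1-\zeta^{-1})}=-\frac{a(n-a)}{2n},\qquad 0\le a<n.
\]

Let $c=c_1(\mathcal{M})=-K+\pi^*(v-l)$. As $\mathcal{M}$ has rank six, $\bigwedge^3\mathcal{M}$ has rank $20$, first Chern class $10c$, and $\ch_2=6\ch_2(\mathcal{M})+2c^2$. Hence
\[
\ch_2(\mathcal{W})-\tfrac12c_1(\mathcal{W})K=6\big(\ch_2(\mathcal{M})-\tfrac12cK\big)+2c^2+8cK .
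\]
The stabilizers act trivially on $\omega$ and on $\det\mathcal{M}$. By Lemma \ref{lem:convex}, the last terms of \eqref{eq:grr} therefore contribute an effective divisor to $d(\mathcal{W})-6d(\mathcal{M})$. Thus
\[
d(\mathcal{W})-6d(\mathcal{M})\ge-16\lambda+\pi_*(2c^2+8cK)=-16\lambda-6\kappa+8(g-1)(v-l).
\]
Substituting \eqref{eq:upper} and \eqref{eq:M}, we find $-14h\ge32\lambda-6\kappa+12h-2(g-1)h$, that is,
\[
40\lambda-6\delta_0+2(g-14)h\ge0 .
\]
Now set $g=14$ and push forward to $\mbar_{14}^{\,\rm irr}$.
\end{proof}

\section{Instanton bundles and half-canonical curves}\label{sec:inst}

We now look for one curve of genus $14$ with a bundle satisfying $(\star)$. Let $U=H^0(\pp^3,\oo(1))$, fix an isomorphism $\bigwedge^4U\cong\cc$, and let $T$ be the tangent bundle of $\pp^3$.

\subsection{Linear complexes}
A \emph{linear complex} is a complex on $\pp^3$, placed in degrees $-1,0,1$, of the form
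\[
\mathcal{A}=\big[H\otimes\oo(-1)\longrightarrow W\otimes\oo\longrightarrow J\otimes\oo(1)\big].
\]
Composing the two matrices gives an element of $\operatorname{Hom}(H,J)\otimes U\otimes U$ whose symmetric part is zero. We call it the \emph{tensor} $A\in\operatorname{Hom}(H,J)\otimes\bigwedge^2U$ of $\mathcal{A}$.

\begin{lemma}\label{lem:monad}
Let $\mathcal{A},\mathcal{A}'$ be linear complexes with tensors $A,A'$. The hypercohomology of $\mathcal{A}\otimes\mathcal{A}'(-2)$ consists of the kernel and the cokernel of $A\wedge A'\colon H\otimes H'\to J\otimes J'$.
\end{lemma}

\begin{proof}
Only the extreme terms $H\otimes H'\otimes\oo(-4)$ and $J\otimes J'\otimes\oo$ have cohomology. So the spectral sequence has a single differential $d_4\colon H\otimes H'\to J\otimes J'$.

Each $z\in H$ defines a morphism to $\mathcal{A}$ from the truncated Koszul complex
\[
\mathcal{U}=\big[\oo(-1)\to U^\vee\otimes\oo\to\textstyle\bigwedge^2U^\vee\otimes\oo(1)\big],
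\]
given by $A(z)$ on the last term. By naturality, $d_4(z\otimes z')=(A(z)\otimes A'(z'))(u)$, where $u\in\bigwedge^2U^\vee\otimes\bigwedge^2U^\vee$ is the differential for $\mathcal{U}\otimes\mathcal{U}(-2)$. The element $u$ is $SL(U)$-invariant, so it is a multiple of the wedge pairing. It is nonzero, because the tensor product of the Koszul complexes of two disjoint lines is exact.
\end{proof}

We use this for two choices of $\mathcal{A}'$. For $\beta\in\bigwedge^2U$, let
\[
\mathcal{P}_\beta=\big[\oo(-1)\to U^\vee\otimes\oo\to\oo(1)\big]
\]
be obtained from $\mathcal{U}$ by applying $\beta$ to the last term. Its tensor is $\beta$. Next, the Euler sequence and its dual show that $\End T$ is the cohomology of
\begin{equation}\label{eq:end}
U\otimes\oo(-1)\longrightarrow(U\otimes U^\vee\oplus\cc)\otimes\oo\longrightarrow U^\vee\otimes\oo(1).
\end{equation}
Up to sign, the tensor of \eqref{eq:end} is the map $U\otimes U\to\bigwedge^2U$, $s\otimes t\mapsto s\wedge t$.

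\subsection{Instantons of charge four}
An instanton bundle of charge $4$ is a rank two bundle $F$ on $\pp^3$ with $c_1=0$, $c_2=4$ and $H^0(F)=H^1(F(-2))=0$. Equivalently, $F$ is the cohomology of a self-dual monad
\[
H\otimes\oo(-1)\longrightarrow W\otimes\oo\longrightarrow H^\vee\otimes\oo(1),
\]
where $\dim H=4$ and $W$ is symplectic of dimension $10$. Its tensor $A$ lies in $S^2H^\vee\otimes\bigwedge^2U$. The bundle $F(-2)$ has no cohomology, and $h^1(F(-1))=h^2(F(-3))=4$.

We use three known facts. The moduli space of these bundles is irreducible \cite{Ba}. They satisfy $H^2(F\otimes F)=0$ \cite{LP}. For general $F$, each twist of $F$ has at most one nonzero cohomology group \cite{HH}.

\begin{proposition}\label{prop:adhm}
Let $F$ be a general instanton bundle of charge $4$. Then:
\begin{enumerate}
\item[(i)] the bundle $\End T\otimes F(-2)$ has no cohomology;
\item[(ii)] $\beta\wedge A\neq0$ in $S^2H^\vee$ for every nonzero $\beta\in\bigwedge^2U$.
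\end{enumerate}
\end{proposition}

\begin{proof}
Both conditions are open, so one example suffices. Let $*\colon\bigwedge^2U\to\bigwedge^2U^\vee$ be the isomorphism given by the wedge pairing. By Lemma \ref{lem:monad} and \eqref{eq:end}, condition (i) says that $*A$ is a nondegenerate skew form on $H\otimes U$.

We recall the ADHM construction \cite{ADHM}. Regard $\hh^r$ as a complex vector space by right multiplication, and write $\dagger$ for the conjugate transpose. A quaternionic Hermitian matrix $P$ defines a complex skew form, namely the $j$-component of $u^\dagger Pw\in\cc\oplus j\cc$. This form is nondegenerate exactly when $P$ is invertible. Taking $U^\vee=\hh^2$, the Hermitian $2\times2$ matrices become a real form of $\bigwedge^2U$. Since $*\beta$ is a constant multiple of $\operatorname{Pf}(\beta)\beta^{-1}$, the operator $*$ becomes, up to a constant, the adjugate
\[
\begin{pmatrix}a&\bar b\\ b&c\end{pmatrix}\longmapsto\begin{pmatrix}c&-\bar b\\ -b&a\end{pmatrix}.
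\]
Here $U$ is identified with $U^\vee$ by the skew form of the identity matrix.

Let $B$ be a symmetric $4\times4$ quaternionic matrix and let $\Lambda$ be a quaternionic row vector. Assume that
\begin{enumerate}
\item[(a)] the matrix $R=B^\dagger B+\Lambda^\dagger\Lambda$ is real;
\item[(b)] for each $q\in\hh$, the matrices $\Lambda$ and $B+qI$ have no common kernel.
\end{enumerate}
Then the map $H\otimes U^\vee=\hh^4\oplus\hh^4\to W=\hh^5$, $(x,y)\mapsto(\Lambda x,Bx+y)$, defines an instanton monad. The forms $A$ and $*A$ correspond to
\[
\begin{pmatrix}R&B^\dagger\\ B&I\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}I&-B^\dagger\\ -B&R\end{pmatrix}.
\]
So (i) holds if $R-BB^\dagger$ is invertible, and (ii) holds if $I$, $R$ and the four real components of $B$ are linearly independent.

We take four small, well separated instantons, as in \cite{CWS}. Put
\[
X=\operatorname{diag}(1,2,3,4),\qquad e=(1,i,j,k),\qquad B=X+\varepsilon Z,\qquad\Lambda=\sqrt{\varepsilon}\,e,
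\]
where $Z$ is symmetric, with zero diagonal and purely imaginary entries. Then $Z^\dagger=-Z$, and (a) becomes
\[
\operatorname{Im}\big((a-b)Z_{ab}+\bar e_ae_b-\varepsilon(Z^2)_{ab}\big)=0,\qquad 1\le a<b\le4 .
\]
By the implicit function theorem, for small $\varepsilon>0$ there is a solution $Z=Z^0+O(\varepsilon)$, where $Z^0_{ab}=\bar e_ae_b/(b-a)$ for $a\neq b$. The kernel of $X+qI$ is zero or a coordinate line, and $e$ vanishes on no coordinate line. As $B+qI$ is invertible for large $|q|$, compactness gives (b) for small $\varepsilon$.

We have $[X,Z^0]=I-e^\dagger e$, and therefore
\[
R-BB^\dagger=\varepsilon\big(e^\dagger e+2[X,Z]\big)=\varepsilon\,(2I-e^\dagger e)+O(\varepsilon^2).
\]
Since $ee^\dagger=4$, we have $(2I-e^\dagger e)^2=4I$. This proves (i).

For (ii), rescale the imaginary components of $B$ by $\varepsilon^{-1}$ and let $\varepsilon\to0$. The six matrices tend to $I,X^2,X$ and the three imaginary components of $Z^0$. The first three are independent diagonal matrices. The last three are nonzero, with disjoint off-diagonal supports.
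\end{proof}

\subsection{The half-canonical curve}
Let $F$ be general. Since $\chi(F(2))=4$, we have $H^1(F(2))=0$. Hence $F$ is $3$-regular and $F(3)$ is globally generated. A general section of $F(3)$ vanishes on a smooth curve $C$ of degree $13$, with resolution
\begin{equation}\label{eq:koszul}
0\longrightarrow\oo(-6)\longrightarrow F(-3)\longrightarrow\oo\longrightarrow\oo_C\longrightarrow0 .
\end{equation}
This gives $H^1(\mathcal{I}_C)=H^1(\mathcal{I}_C(1))=H^0(\mathcal{I}_C(2))=0$. By adjunction, $\theta=\oo_C(1)$ is a theta characteristic. So $C$ is connected of genus $14$, we have $H^0(\theta)=U$, and $S^2U\to H^0(\omega_C)$ is injective.

\begin{lemma}\label{lem:star}
The bundle $E_0=\theta\otimes\cc^2$ satisfies $(\star)$.
\end{lemma}

\begin{proof}
For the $x_i$ take four points spanning $\pp^3$. Only the last condition needs an argument. Since $M_{E_0}^\vee=T(-1)|_C^{\oplus2}$, we have
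\[
\textstyle\bigwedge^3M_{E_0}\otimes\omega_C\cong\bigwedge^3M_{E_0}^\vee\cong\theta^{\oplus2}\oplus(\End T)(1)|_C^{\oplus2}.
\]
From \eqref{eq:end} we get $h^0((\End T)(1))=68-4-40=24$ and $H^1((\End T)(1))=0$. By duality, $H^2((\End T)(-5))=0$. Tensoring \eqref{eq:koszul} with $(\End T)(1)$ and using Proposition \ref{prop:adhm}(i) gives $h^0((\End T)(1)|_C)\le24$. The total is at most $8+48=56$.
\end{proof}

\section{Deforming to the general curve}\label{sec:def}

We keep the curve $C$ of the previous section. Half-canonical space curves are special in moduli, so we must show that $E_0$ deforms with all its sections to a general curve. This requires information to first and to second order.

\begin{lemma}\label{lem:gauss}
The Gaussian map $\bigwedge^2U\to H^0(\omega_C^2)$, $s\wedge t\mapsto s\,dt-t\,ds$, is injective.
\end{lemma}

\begin{proof}
Its kernel lies in $H^0(N_{C/\pp^3}^\vee(2))=H^0(F(-1)|_C)$. Tensor \eqref{eq:koszul} with $F(-1)$. The relevant groups are $H^0(F(-1))$, $H^1(F\otimes F(-4))=H^2(F\otimes F)^\vee$ and $H^2(F(-7))=H^1(F(3))^\vee$, and all three vanish.
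\end{proof}

Let $N\subset H^1(\oo_C)$ be the annihilator of $S^2U$; it has dimension four. We represent its elements by $(0,1)$-forms. For $\eta\in N$ and $s\in U$, the class of $\eta s$ in $H^1(\theta)$ is zero, so $\eta s=\bar\partial u^\eta_s$ for a smooth section $u^\eta_s$ of $\theta$. Define a quadratic map $\gamma\colon N\to\bigwedge^2U^\vee$ by
\[
\gamma(\eta)(s\wedge t)=\int_C\eta\,\big(t\,u^\eta_s-s\,u^\eta_t\big).
\]
It does not depend on the choices, because $\eta$ annihilates $S^2U$.

\begin{lemma}\label{lem:massey}
The map $N^3\to\bigwedge^2U^\vee$, $(\eta_1,\eta_2,\eta_3)\mapsto\sum\gamma(\eta_k)$, is dominant.
\end{lemma}

\begin{proof}
Fix $0\ne\beta\in\bigwedge^2U$. For a coherent sheaf $\mathcal{G}$ on $\pp^3$, the second differential in the spectral sequence of $\mathcal{P}_\beta\otimes\mathcal{G}(1)$ induces a map
\[
m_\beta\colon\{\eta\in H^i(\mathcal{G}):U\cdot\eta=0\}\longrightarrow H^{i-1}(\mathcal{G}(2))\big/\,U\cdot H^{i-1}(\mathcal{G}(1)).
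\]
Up to sign, it commutes with morphisms of sheaves and with connecting maps. For $\mathcal{G}=\oo_C$ it is the map $N\to H^0(\omega_C)/S^2U=N^\vee$ given by $m_{s\wedge t}(\eta)=\pm(t\,u^\eta_s-s\,u^\eta_t)$. Stokes' theorem gives $\int\eta't\,u^\eta_s=-\int\eta s\,u^{\eta'}_t$, so this map is symmetric. Its quadratic form is $\pm\gamma(\,\cdot\,)(\beta)$.

By \eqref{eq:koszul}, $H^2(F(-3))$ embeds in $H^2(\mathcal{I}_C)=H^1(\oo_C)$. It has dimension four and is killed by $U$, so it equals $N$. Similarly, $H^1(F(-1))=H^1(\mathcal{I}_C(2))=N^\vee$. Thus $m_\beta$ for $\oo_C$ agrees up to sign with $m_\beta$ for $F(-3)$. The latter is the only differential in the spectral sequence of $\mathcal{P}_\beta\otimes F(-2)$. By Lemma \ref{lem:monad} it has the same rank as $\beta\wedge A$, which is nonzero by Proposition \ref{prop:adhm}(ii).

It follows that the image of $\gamma$ spans the six-dimensional space $\bigwedge^2U^\vee$. Choose a holomorphic arc in $N$ whose image $c(z)$ still spans it. The Wronskian of $c$ is nonzero, so the six vectors $c(z_k),c'(z_k)$ are independent for general $z_1,z_2,z_3$. Hence the map in the statement has surjective differential at some point.
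\end{proof}

\begin{proposition}\label{prop:general}
The general curve of genus $14$ carries a bundle satisfying $(\star)$.
\end{proposition}

\begin{proof}
Choose linear spaces of Dolbeault representatives for $\mu\in H^1(T_C)$ and $a\in H^1(\oo_C)\otimes\mathfrak{sl}_2$. For small $\mu$, the curves $C_\mu$ with Beltrami differential $\mu$ form a Kuranishi family. Consider the operator on smooth sections of $E_0$ given in a local coordinate by
\[
\bar\partial+P,\qquad P=-\mu\,\partial-\tfrac12(\partial\mu)+a .
\]
Its local solutions are the holomorphic sections of a rank two bundle $E_{\mu,a}$ on $C_\mu$ with canonical determinant.

Write $\langle t,s\rangle=\int_C\det(t,s)$. Integration by parts shows that $\langle t,(\bar\partial+P)s\rangle$ is symmetric in $s$ and $t$. Eliminating a complement of $V=H^0(E_0)=U\otimes\cc^2$ in the usual way, we obtain a holomorphic germ $q(\mu,a)\in S^2V^\vee$ with $\ker q(\mu,a)\cong H^0(E_{\mu,a})$. Explicitly,
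\[
q(\mu,a)(s,t)=\langle t,Ps\rangle-\langle t,PGPs\rangle+\cdots,
\]
where $G$ is a Green operator for $\bar\partial$. We examine it in the decomposition
\[
S^2V^\vee=(S^2U^\vee\otimes S^2\cc^2)\oplus\textstyle\bigwedge^2U^\vee .
\]

Let $L(\mu,a)$ be the linear term. In the variable $a$, it maps onto the first summand with kernel $N\otimes\mathfrak{sl}_2$. In the variable $\mu$, it is a nonzero multiple of the transpose of the Gaussian map, as in \cite{Na}. By Lemma \ref{lem:gauss} this maps onto the second summand. So $L$ is surjective.

Let $Q(a_1)$ be the quadratic term at $a_1=\sum_k\eta_k\otimes\sigma_k\in N\otimes\mathfrak{sl}_2$, where the $\sigma_k$ are the Pauli matrices. The scalar part of $\sigma_k\sigma_m$ is $\delta_{km}$. Hence the component of $Q(a_1)$ in $\bigwedge^2U^\vee$ is a nonzero constant times $\sum\gamma(\eta_k)$. By Lemma \ref{lem:massey}, we can fix $a_1^0$ at which this component is a submersion. Then choose $(\mu^0,a_2^0)$ with $L(\mu^0,a_2^0)=-Q(a_1^0)$.

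For $a_1\in N\otimes\mathfrak{sl}_2$, the function $\tau^{-2}q(\tau^2\mu,\ \tau a_1+\tau^2a_2)$ extends holomorphically to $\tau=0$, where it equals $L(\mu,a_2)+Q(a_1)$. At the chosen point it vanishes and is a submersion in $(a_1,a_2)$. By the implicit function theorem, it has a nearby zero for every small $\tau$ and every $\mu$ near $\mu^0$.

Fixing a small $\tau\ne0$, we obtain a nonempty open subset of the Kuranishi space whose curves carry bundles close to $E_0$ with $h^0=8$. In a family with $h^0=8$ the remaining conditions of $(\star)$ are open, so these bundles satisfy $(\star)$ by Lemma \ref{lem:star}. The set of curves admitting such a bundle is a countable union of constructible sets. It contains an analytic open set, and hence a Zariski open set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:slope}]
By Propositions \ref{prop:ineq} and \ref{prop:general}, there is an effective $\qq$-divisor on $\mbar_{14}$, with no boundary divisor in its support, of class $20\lambda-\sum_{i=0}^7b_i\delta_i$ with $b_0\ge3$. For such a divisor, \cite[Theorem 1.1]{FP} gives $b_1\ge12b_0-20\ge16$ and
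\[
b_i\ge(6i+18)b_0-20(i+1)\ge34-2i\ge20\qquad\text{for }2\le i\le7 .
\]
Adding boundary divisors gives the stated class.
\end{proof}

\section{Kodaira dimension of $\overline{\mathcal{M}}_{14,n}$}\label{sec:pointed}

On $\mbar_{14,7}$ put $\psi=\sum\psi_i$ and write the boundary as $\dirr+\delta'+\delta''$. Here $\delta''=\sum_{|S|\ge2}\delta_{0:S}$, and $\delta'$ is the sum of the divisors $\delta_{i:S}$ in which both components have positive genus. The canonical class is
\[
K_{\mbar_{14,7}}=13\lambda+\psi-2(\dirr+\delta'+\delta'')-\delta_{1:\varnothing}.
\]
We use three $\qq$-effective classes. The first is the pullback of the class in Proposition \ref{prop:slope}:
\[
D_1=20\lambda-3\dirr-16\delta'.
\]

The second comes from Logan's divisor \cite{Lo}. Let $\pi$ be the universal curve and let $\Sigma=p_1+\dots+p_7$. The evaluation $\pi_*\omega\to\pi_*(\omega|_{2\Sigma})$ is a generically bijective map of bundles of rank $14$, and its determinant has class $3\psi-\lambda$. Along $\Delta_{0:S}$ it vanishes to order at least $1+2+\dots+2|S|\ge10$, as one sees by rescaling a local coordinate at the colliding points. So the class
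\[
D_2=3\psi-\lambda-10\delta''
\]
is effective. The third class is given by the next lemma.

\begin{lemma}\label{lem:quadrics}
There is a $\qq$-effective class $D_3=35\lambda-7\dirr+33\psi+\Gamma$, where $\Gamma$ is a linear combination of the components of $\delta'+\delta''$.
\end{lemma}

\begin{proof}
We work over the open set of irreducible pointed curves. The locus where $h^0(\oo_C(\Sigma))\ge2$ has codimension at least two. Indeed, it is empty over the general curve, which has gonality $8$, and it contains no fibre of the map to $\mbar_{14}$. Away from this locus, the sheaves
\[
\mathcal{F}_1=\pi_*\omega(-\Sigma)\qquad\text{and}\qquad\mathcal{F}_2=\pi_*\omega^2(-2\Sigma)
\]
are bundles of ranks $7$ and $25$, with $c_1(\mathcal{F}_1)=\lambda-\psi$ and $c_1(\mathcal{F}_2)=13\lambda-\dirr-5\psi$.

For a general pointed curve, $\omega_C(-\Sigma)$ is a general $\mathfrak{g}^6_{19}$. The maximal rank theorem for quadrics \cite{JP} says that $S^2\mathcal{F}_1\to\mathcal{F}_2$ is then surjective. So its kernel $I_2$ has dimension three.

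Since $H^0(\omega_C(-2\Sigma))=0$, the images of $p_1,\dots,p_7$ span $\pp^6$. A quadric in $I_2$, viewed as a symmetric bilinear form, vanishes at each pair $(p_i,p_i)$. It is therefore determined by its values at the pairs $(p_i,p_j)$ with $i<j$. Hence there is a set $\Pi$ of three such pairs for which the map of rank $28$ bundles
\[
S^2\mathcal{F}_1\longrightarrow\mathcal{F}_2\oplus\bigoplus_{(i,j)\in\Pi}\omega(-\Sigma)|_{p_i}\otimes\omega(-\Sigma)|_{p_j}
\]
is generically bijective. Its degeneracy divisor has class
\[
5\lambda-\dirr+3\psi+2\sum_{(i,j)\in\Pi}(\psi_i+\psi_j).
\]
Averaging over $\mathfrak{S}_7$ gives $5\lambda-\dirr+\frac{33}{7}\psi$. Multiply by seven and take the closure.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
We have
\[
K_{\mbar_{14,7}}=\tfrac23D_1+\tfrac13D_2+\Gamma_0,\qquad\Gamma_0=\tfrac{26}{3}\delta'-\delta_{1:\varnothing}+\tfrac43\delta'' .
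\]
Every component of $\delta'+\delta''$ occurs in $\Gamma_0$ with coefficient greater than one. Modulo these components,
\[
7D_1+34D_2=106\lambda-21\dirr+102\psi=3D_3+\lambda+3\psi .
\]
So for small rational $t>0$,
\[
K_{\mbar_{14,7}}=t(\lambda+3\psi)+\big(\tfrac23-7t\big)D_1+\big(\tfrac13-34t\big)D_2+3tD_3+\Gamma_t,
\]
where $\Gamma_t$ is still a combination of all the components of $\delta'+\delta''$ with coefficients greater than one. The class $\lambda+3\psi$ is big. Hence both $K_{\mbar_{14,7}}$ and $K_{\mbar_{14,7}}-\sum_{|S|=2}\delta_{0:S}$ are big.

Pluricanonical forms on the smooth locus of $\mbar_{14,7}$ extend to a resolution \cite{Lo}, so $\mbar_{14,7}$ is of general type. If $\mbar_{g,n}$ is of general type then so is $\mbar_{g,n+1}$ \cite{Lo}, and Theorem \ref{thm1} follows.

The second big class is the pullback of the canonical class of $\mbar_{14,7}/\mathfrak{S}_7$. Pluricanonical forms on the smooth locus of this quotient also extend to a resolution \cite[\S1]{FV1}. This proves Theorem \ref{thm2}.
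\end{proof}

\end{document}
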